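\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}

\begin{document}

\title{Nil rings with finitely generated adjoint groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Must a nil ring be nilpotent if its adjoint group is finitely generated? We show that the answer to this open question is no. For every prime $p$ we construct an infinite-dimensional graded nil algebra $R$ over $\F_p$ such that the entire group $1+R$ is generated by six elements. The same construction gives a six-generator example with torsion-free additive group. The algebra $R$ is finitely generated as a Lie algebra, every finitely generated subgroup of $1+R$ is closed in the $R$-adic topology, and $1+R$ has property (T) when $p \geq 29$. As applications, we obtain infinite local rings with finitely generated unit groups, and we determine the characteristics in which an infinite finitely generated $2$-group occurs as a group of units.
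\end{abstract}

\maketitle

\section{Introduction}

A ring $R$ without identity is {\bf radical} if the formal expressions $1+r$, with $r \in R$, form a group under multiplication. This group $1+R$ is the {\bf adjoint group} of $R$. Every nil ring is radical. In 1964, Golod \cite{golod} solved the general Burnside problem by constructing a finitely generated, infinite-dimensional nil algebra over $\F_p$ and passing to a finitely generated subgroup of its adjoint group. Can the whole adjoint group be finitely generated? More generally, is there a radical ring that is not nilpotent and has a finitely generated adjoint group?

This problem comes from the work of Amberg, Kazarin and Sysak on radical rings; see \cite{ak, sysak} for the background and \cite{greenfeld} for the problem itself. Stronger finiteness conditions are known to force nilpotence. Watters \cite{watters} proved this for the maximal condition on subgroups, and Greenfeld \cite{greenfeld} proved it for bounded generation. In the other direction, the closest results we know are the following two. Greenfeld \cite{greenfeld} constructed a finitely generated, infinite-dimensional nil algebra whose adjoint group is generated by elements of bounded order. Bell and Madill \cite{bm} constructed an infinite-dimensional graded algebra that is finitely generated as a Lie algebra and whose homogeneous elements of positive degree are nilpotent. Their algebra is primitive, so it is far from radical.

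We settle the problem for both nil rings and radical rings.

\begin{theorem}\label{main}
For every prime $p$ there is a nil algebra over $\F_p$ that is not nilpotent and whose adjoint group is generated by six elements. There is also a nil ring with these two properties whose additive group is torsion-free.
\end{theorem}

\noindent The number six relies on a theorem of Badkobeh and Ochem about infinite words. Without that theorem, the proof is self-contained and gives nine.

Our construction has a parallel in the way Chebolu and Lockridge treat Fuchs' problem, which asks for the groups that occur as unit groups of rings. In \cite[\S 4]{cl} they replace a ring of characteristic $2$ with unit group $G$ by a quotient of $\F_2[G]$. They then select a unit, such as $1+xy$. It has to equal some element of $G$, so one of a list of relations must hold, and for the groups they study every relation on the list leads to a contradiction. We use similar relations to build a ring. For every unit in turn, we impose a relation identifying it with an element of a fixed finitely generated group. If that group is dense among the units, then the list always contains a relation of very high degree, and such relations can be made harmless.

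We therefore need an algebra that has a finitely generated dense group of units and also survives many relations of high degree. A free algebra has only the second property. In \S \ref{monomial} we obtain both, by taking a monomial algebra of the kind used by Bell and Madill and splitting its generators into several copies. In \S \ref{nil} we impose the relations and prove the following more precise form of Theorem \ref{main}.

\begin{theorem}\label{precise}
Let $k$ be a nonzero commutative unital ring whose additive group is generated by $s$ elements, and let $e$ be a positive integer. Put $d = 6$ if $e = 1$, and $d = 5(e+1)$ otherwise. There is a graded $k$-algebra $R = \bigoplus_{n \geq 1} R_n$, generated by at most $d$ elements of degree one, with the following properties.
\begin{enumerate}
\item For every commutative $k$-algebra $C$, any $e$ elements of $C \otimes_k R$ generate a nilpotent subalgebra. In particular, $R$ is nil. \label{p-nil}
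\item For every field $F$ that is a $k$-algebra, $\dim_F (F \otimes_k R_n)$ grows exponentially with $n$. In particular, $R$ is not nilpotent. \label{p-growth}
\item Every finitely generated subgroup $H$ of $1+R$ satisfies $H = \bigcap_n H(1+R^n)$. \label{p-closed}
\item The group $1+R$ is generated by $sd$ elements, and $R$ is generated by $d$ elements as a Lie algebra over $k$. \label{p-fg}
\end{enumerate}
\end{theorem}

\noindent The relations that give (\ref{p-nil}) are Golod's. The device that gives (\ref{p-closed}) is adapted from Ershov and Jaikin-Zapirain \cite{ej-pwd}, who used relators of high degree to make the finitely generated subgroups of a group closed.

In \S \ref{units} we return to unit groups. As in \cite{cl}, a group is {\bf realizable in characteristic $n$} if some unital ring of characteristic $n$ has it as its group of units.

\begin{theorem}\label{unitthm}
\begin{enumerate}
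\item Every finite field is the residue field of an infinite local ring whose group of units is finitely generated. \label{u-local}
\item Let $n$ be a positive integer. Some infinite finitely generated $2$-group is realizable in characteristic $n$ if and only if $n = 2^a p_1 \cdots p_j$, where $a \geq 1$, $j \geq 0$, and the $p_i$ are distinct Fermat primes. \label{u-char}
\end{enumerate}
\end{theorem}

\section{Preliminaries}\label{prelim}

Our graded algebras have the form $R = \bigoplus_{n \geq 1} R_n$ and are generated by $R_1$, so that $R^n = \bigoplus_{i \geq n} R_i$. We write $\widehat{R} = \prod_{n \geq 1} R_n$ for the completion. The set $1 + \widehat{R}$ is always a group, and $1+R$ is a subgroup when $R$ is nil. In that case the {\bf closure} of a subgroup $H \leq 1+R$ is $\bigcap_n H(1+R^n)$. We call $H$ {\bf closed} if it equals its closure, and {\bf dense} if its closure is $1+R$.

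Let $[R_1, R_{n-1}]$ denote the additive subgroup generated by the elements $xy - yx$ with $x \in R_1$ and $y \in R_{n-1}$. The following standard calculation will supply dense subgroups.

\begin{proposition}\label{dense}
Let $R$ be a graded nil algebra with $R_n = [R_1, R_{n-1}]$ for all $n \geq 2$. If $a_1, \dots, a_m$ generate the additive group $R_1$, then $H = \langle 1+a_1, \dots, 1+a_m \rangle$ is dense in $1+R$.
\end{proposition}

\begin{proof}
Taking the component of degree $n$ is a homomorphism from $1+R^n$ onto $(R_n, +)$ with kernel $1+R^{n+1}$. Let $L_n$ be the image of $H \cap (1+R^n)$. By hypothesis, $L_1 = R_1$.

Let $n \geq 2$ and suppose that $L_{n-1} = R_{n-1}$. Given $x \in R_1$ and $y \in R_{n-1}$, choose $g, h \in H$ with $g \in 1+x+R^2$ and $h \in 1+y+R^n$. Then
\[ g^{-1}h^{-1}gh = 1 + (hg)^{-1}(gh-hg) \in 1 + (xy-yx) + R^{n+1}. \]
Hence $L_n = R_n$. It follows that $1+R^n \subseteq H(1+R^{n+1})$ for all $n \geq 1$, and therefore $1+R = H(1+R^n)$ for all $n$.
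\end{proof}

We also need some combinatorics. Let $\omega = \omega_1\omega_2\cdots$ be an infinite word over a finite alphabet. The block $\omega_i \cdots \omega_{i+n-1}$ is the {\bf factor} of length $n$ at position $i$. The {\bf rotations} of a finite word $a_1 \cdots a_n$ are the words $a_{t+1} \cdots a_n a_1 \cdots a_t$. We say that $\omega$ is {\bf conjugacy-free} if every factor of length at least $2$ has a rotation that is not a factor. Bell and Madill \cite{bm} found such a word on twelve letters, and Gamard, Ochem, Richomme and S\'e\'ebold \cite{gors} found one on six. Here is an example, made from the paperfolding sequence, that is quick to verify.

\begin{proposition}\label{folding}
For $i \geq 1$, let $f(i) \in \{1,3\}$ be the residue modulo $4$ of the largest odd divisor of $i$, and let
\[ \omega_i = (i \bmod 2,\ f(i),\ f(i+1)). \]
This defines a word $\omega$ over an alphabet of eight letters.
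\begin{enumerate}
\item Let $n \geq 2$ and $2^r \leq n$. If the factors of length $n-1$ at positions $i$ and $j$ are equal, then $i \equiv j \pmod{2^{r+1}}$. \label{position}
\item The word $\omega$ is conjugacy-free. \label{cfree}
\end{enumerate}
\end{proposition}

\begin{proof}
The hypothesis of (\ref{position}) gives $i \equiv j \pmod 2$ and $f(i+t) = f(j+t)$ for $0 \leq t < n$. This settles the case $r = 0$. Let $r \geq 1$, and assume by induction that $i \equiv j \pmod{2^r}$. Choose $t$ with $0 \leq t < 2^r$ and $i+t \equiv 2^{r-1} \pmod{2^r}$. Each of $i+t$ and $j+t$ is $2^{r-1}$ times an odd number, and these two odd numbers agree modulo $4$. Thus $i \equiv j \pmod{2^{r+1}}$.

For (\ref{cfree}), suppose that all rotations of a word $u$ of length $n \geq 2$ are factors. Choose $r$ with $2^r \leq n < 2^{r+1}$. For $0 \leq t \leq n$, let $u_t$ be obtained by moving the first $t$ letters of $u$ to the end, and let $i_t$ be a position where $u_t$ occurs. We may take $i_n = i_0$. The last $n-1$ letters of $u_t$ are the first $n-1$ letters of $u_{t+1}$, so $i_{t+1} \equiv i_t + 1 \pmod{2^{r+1}}$ by (\ref{position}). Adding these congruences shows that $2^{r+1}$ divides $n$, a contradiction.
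\end{proof}

The next result is used only to reduce the number of generators.

\begin{theorem}[\cite{bo}]\label{five}
There is a conjugacy-free infinite word over an alphabet of five letters.
\end{theorem}

\begin{corollary}\label{gaps}
There are a conjugacy-free infinite word $\omega$ over an alphabet of at most five letters and an integer $L$ such that every factor of $\omega$ of length $L$ contains every letter.
\end{corollary}

\begin{proof}
Choose a conjugacy-free word $\omega$ over an alphabet of the least possible size. Suppose that arbitrarily long factors omit some letter $a$. By K\"onig's lemma, there is an infinite word that omits $a$ and all of whose factors are factors of $\omega$. This word is again conjugacy-free, contrary to minimality.
\end{proof}

\section{Monomial algebras}\label{monomial}

Fix a nonzero commutative unital ring $k$ and a conjugacy-free word $\omega$ over a finite alphabet $\Sigma$. For each $a \in \Sigma$ choose a finite nonempty set $X_a$ of variables, and let $X$ be the disjoint union of these sets. The {\bf pattern} of a noncommutative monomial in $X$ is the word obtained by replacing each variable in $X_a$ by $a$. A monomial is {\bf legal} if its pattern is a factor of $\omega$.

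Let $A$ be the quotient of the free $k$-algebra without identity on $X$ by the ideal spanned by the illegal monomials. It is graded by length, and the nonempty legal monomials form a basis. The following argument is that of Bell and Madill \cite{bm}. What matters for us is that it does not depend on the sizes of the sets $X_a$.

\begin{proposition}\label{commutators}
We have $A_n = [A_1, A_{n-1}]$ for all $n \geq 2$.
\end{proposition}

\begin{proof}
The subgroup $[A_1, A_{n-1}]$ is a $k$-submodule of $A_n$. Modulo this submodule, a monomial $xv$ with $x \in X$ is congruent to $vx$. So every monomial of degree $n$ is congruent to all of its rotations. At least one rotation is illegal, and is therefore zero in $A$.
\end{proof}

Put $d_i = |X_{\omega_i}|$. From now on we assume that there are real numbers $c > 0$ and $\lambda > 1$ such that
\begin{equation}\label{branching}
d_{i+1} d_{i+2} \cdots d_{i+n} \geq c\lambda^n \quad \text{for all } i, n \geq 0.
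\end{equation}

\begin{ex}[Splitting one letter]\label{one}
Take $\omega$ and $L$ as in Corollary \ref{gaps}. Let one set $X_a$ have two elements and let the others have one. Then $|X| \leq 6$. The product in (\ref{branching}) is at least $2^{\lfloor n/L \rfloor}$, so we may take $c = 1/2$ and $\lambda = 2^{1/L}$. If Proposition \ref{folding} is used in place of Theorem \ref{five}, the same recipe gives $|X| \leq 9$.
\end{ex}

\begin{ex}[Splitting every letter]\label{all}
Take the same word, and let each $X_a$ have $e+1$ elements. Then $|X| \leq 5(e+1)$, and we may take $c = 1$ and $\lambda = e+1$.
\end{ex}

The algebra $A$ has too many defining relations for the Golod--Shafarevich criterion \cite{gs} to apply to it. We will instead carry out the Golod--Shafarevich count in a module that follows $\omega$ from left to right. The defining relations of $A$ hold there automatically, so only the new relations are counted.

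Fix $\kappa$ with $1 < \kappa < \lambda$, and put $\varepsilon = 1 - \kappa/\lambda$. The {\bf weight} of a family $\mathcal{R}$ of homogeneous elements of $A$ is $\sum_{\rho \in \mathcal{R}} \kappa^{1 - \deg \rho}$.

\begin{proposition}\label{survive}
Let $I$ be the ideal of $A$ generated by a family $\mathcal{R}$ of homogeneous elements of weight at most $c\varepsilon$, and let $R = A/I$. If a field $F$ is a $k$-algebra, then $\dim_F (F \otimes_k R_n) \geq c\kappa^n$ for all $n \geq 1$.
\end{proposition}

\begin{proof}
After extending scalars, we may assume that $k = F$. For $n \geq 0$, let $M_n$ be the vector space whose basis is the set of monomials with pattern $\omega_1 \cdots \omega_n$, and let $M = \bigoplus_{n \geq 0} M_n$. A variable $x$ acts on a basis element $u \in M_{n-1}$ by
\[ u \cdot x = \begin{cases} ux & \text{if } x \in X_{\omega_n}, \\ 0 & \text{otherwise.} \end{cases} \]
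Illegal monomials act as zero, so $M$ is a graded right $A$-module. Let $N = MI$, and let $m_n = \dim M_n/N_n$. Thus $m_0 = 1$. We put $M_n = 0$ and $m_n = 0$ for $n < 0$. Acting on the empty monomial maps $R_n$ onto $M_n/N_n$, so it is enough to show that $m_n \geq c\kappa^n$.

The space $N$ is spanned by the elements $u\rho v$, where $u \in M$, $\rho \in \mathcal{R}$, and $v$ is a possibly empty monomial. Separating the terms with $v$ empty, we get
\[ N_n = N_{n-1}A_1 + \sum_{\rho \in \mathcal{R}} M_{n - \deg \rho}\, \rho \qquad (n \geq 1). \]
The action identifies $M_n$ with the direct sum of $d_n$ copies of $M_{n-1}$, one for each variable in $X_{\omega_n}$. It identifies $N_{n-1}A_1$ with the direct sum of the corresponding copies of $N_{n-1}$. Hence $M_n/N_{n-1}A_1$ has dimension $d_n m_{n-1}$. Moreover, $N_{n - \deg \rho}\, \rho \subseteq N_{n-1}A_1$, so the image of $M_{n - \deg \rho}\, \rho$ in this quotient has dimension at most $m_{n - \deg \rho}$. Therefore
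\begin{equation}\label{recursion}
m_n \geq d_n m_{n-1} - \sum_{\rho \in \mathcal{R}} m_{n - \deg \rho}.
\end{equation}

We claim that $m_n \geq (1-\varepsilon) d_n m_{n-1}$ for all $n \geq 1$. Assume this for all positive indices less than $n$. For $1 \leq t \leq n$, condition (\ref{branching}) then gives
\[ m_{n-1} \geq (1-\varepsilon)^{t-1} d_{n-t+1} \cdots d_{n-1}\, m_{n-t} \geq c\kappa^{t-1} m_{n-t}. \]
So the sum in (\ref{recursion}) is at most
\[ c^{-1} m_{n-1} \sum_{\rho \in \mathcal{R}} \kappa^{1 - \deg \rho} \leq \varepsilon m_{n-1} \leq \varepsilon d_n m_{n-1}, \]
which proves the claim. Finally, $m_n \geq (1-\varepsilon)^n d_1 \cdots d_n \geq c\kappa^n$.
\end{proof}

\section{Nil algebras}\label{nil}

We keep the notation of \S \ref{monomial}. Proposition \ref{survive} allows relations of total weight $c\varepsilon$. We use half of this to make the quotient nil, by the method of \cite{golod}, and the other half to identify units with group elements.

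\begin{proposition}\label{golod}
Let $e$ be a positive integer with $e < \kappa$. There is a family $\mathcal{G}$ of homogeneous elements of $A$, of weight at most $c\varepsilon/2$, such that for every commutative $k$-algebra $C$, any $e$ elements of $C \otimes_k (A/(\mathcal{G}))$ generate a nilpotent subalgebra.
\end{proposition}

\begin{proof}
Fix $m \geq 1$, and let $U$ be the finite set of nonempty legal monomials of degree at most $m$. Introduce $\nu = e|U|$ central indeterminates $t_{j,u}$, and put
\[ g_j = \sum_{u \in U} t_{j,u}\, u \qquad (1 \leq j \leq e). \]
Each of the $e^n$ products $g_{j_1} \cdots g_{j_n}$ is a polynomial in the $t_{j,u}$ with at most $(n+1)^\nu$ nonzero coefficients. Each coefficient is a sum of products of the same $n$ monomials in various orders, so it is a homogeneous element of $A$ of degree at least $n$. The family of all these coefficients has weight at most $e^n (n+1)^\nu \kappa^{1-n}$, which tends to $0$ as $n$ grows. Choose $n$ so that the weight is at most $c\varepsilon/2^{m+1}$, and call the resulting family $\mathcal{G}_m$.

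The union $\mathcal{G}$ of the $\mathcal{G}_m$ has weight at most $c\varepsilon/2$. Any $e$ elements of $C \otimes_k (A/(\mathcal{G}))$ are obtained from $g_1, \dots, g_e$, for some $m$, by giving the indeterminates values in $C$. All their products of the corresponding length $n$ vanish.
\end{proof}

\begin{proposition}\label{closing}
Suppose that $k$ is countable, and let $\mathcal{G}$ be as in Proposition \ref{golod}. There is a family $\mathcal{S}$ of homogeneous elements of $A$, of weight at most $c\varepsilon/2$, such that for $R = A/(\mathcal{G} \cup \mathcal{S})$ every finitely generated subgroup of $1+R$ is closed.
\end{proposition}

\begin{proof}
Since $A$ is countable, we may list all pairs consisting of an element of $A$ and a finite subset of $A$ as $(a_1, B_1), (a_2, B_2), \dots$. Let $H_i$ be the subgroup of $1 + \widehat{A}$ generated by $1+B_i$. Choose positive integers $n_1 < n_2 < \cdots$ such that
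\begin{equation}\label{budget}
\sum_{i \geq 1} \sum_{n \geq n_i} \kappa^{1-n} \leq c\varepsilon/2.
\end{equation}

We define graded ideals $I_0 \subseteq I_1 \subseteq \cdots$ of $A$, starting with $I_0 = (\mathcal{G})$. At stage $i \geq 1$, call an element $w \in H_i$ {\bf suitable} if every homogeneous component of $1 + a_i - w$ of degree less than $n_i$ lies in $I_{i-1}$. If there is no suitable element, put $I_i = I_{i-1}$. Otherwise choose a suitable element $w_i$, and let $I_i$ be generated by $I_{i-1}$ and the homogeneous components of $1 + a_i - w_i$ of degree at least $n_i$.

Let $\mathcal{S}$ be the family of all components adjoined in this way. Stage $i$ contributes at most one element in each degree $n \geq n_i$, so $\mathcal{S}$ has weight at most $c\varepsilon/2$ by (\ref{budget}). Put $I = \bigcup_i I_i$ and $R = A/I$. Because the $n_i$ increase, the ideals $I$ and $I_{i-1}$ agree in all degrees less than $n_i$.

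Let $\pi$ denote the natural map $\widehat{A} \longrightarrow \widehat{R}$, and also the induced map of adjoint groups. As $R$ is nil, $1+R$ is a subgroup of $1 + \widehat{R}$, and $\pi(H_i)$ is the subgroup of $1+R$ generated by $1 + \pi(B_i)$.

Now let $H$ be a finitely generated subgroup of $1+R$, and let $g$ lie in its closure. Choose $i$ with $H = \pi(H_i)$ and $g = 1 + \pi(a_i)$. Since $g \in H(1+R^{n_i})$, there is an element $w \in H_i$ such that all components of $1 + a_i - w$ of degree less than $n_i$ lie in $I$. These components then lie in $I_{i-1}$, so $w$ is suitable. An element $w_i$ was therefore chosen at stage $i$, and every component of $1 + a_i - w_i$ lies in $I$. Thus $g = \pi(w_i) \in H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Construct $A$ as in Example \ref{one} if $e = 1$, and as in Example \ref{all} otherwise. In both cases $|X| \leq d$ and $\lambda > e$, so we may choose $\kappa$ with $e < \kappa < \lambda$. The ring $k$ is countable. Let $R = A/(\mathcal{G} \cup \mathcal{S})$ be the algebra of Proposition \ref{closing}. Statements (\ref{p-nil}), (\ref{p-growth}) and (\ref{p-closed}) follow from Propositions \ref{golod}, \ref{survive} and \ref{closing}, respectively.

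By Proposition \ref{commutators}, we have $R_n = [R_1, R_{n-1}]$ for $n \geq 2$. So the image of $X$ generates $R$ as a Lie algebra. Let $b_1, \dots, b_s$ generate the additive group of $k$. The elements $b_j x$, with $1 \leq j \leq s$ and $x \in X$, generate the additive group $R_1$. By Proposition \ref{dense}, the subgroup generated by the elements $1 + b_j x$ is dense in $1+R$. By (\ref{p-closed}) it is also closed, so it equals $1+R$. This proves (\ref{p-fg}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the first statement, apply Theorem \ref{precise} with $k = \F_p$ and $s = e = 1$. For the second, apply it with $k = \Z$ and $s = e = 1$, and let $T$ be the ideal of elements of $R$ of finite additive order. The ring $R/T$ is nil and torsion-free, and its adjoint group is a quotient of $1+R$. It is not nilpotent, because $\Q \otimes (R/T) = \Q \otimes R$ is not.
\end{proof}

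We can now say exactly over which fields such algebras exist. The answer differs from the answer to the corresponding question for Lie algebras.

\begin{corollary}
Let $F$ be a field.
\begin{enumerate}
\item There is a non-nilpotent radical $F$-algebra with finitely generated adjoint group if and only if $F$ is finite.
\item There is always an infinite-dimensional nil $F$-algebra that is generated by six elements as a Lie algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
If $F$ is finite, take $k = F$ in Theorem \ref{precise}. Conversely, let $R$ be a nonzero radical $F$-algebra whose adjoint group is generated by $1+a_1, \dots, 1+a_m$. Let $J$ be the right ideal of the unital algebra $F \oplus R$ generated by the $a_i$. Then $1+J$ is a subgroup of $1+R$, so $J = R$. Nakayama's lemma now gives $R \neq R^2$. The additive group of the nonzero vector space $R/R^2$ is a quotient of $1+R$, so it is finitely generated. Hence $F$ is finite.

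For the second statement, take $F \otimes_{\Z} R$, where $R$ is given by Theorem \ref{precise} with $k = \Z$ and $e = 1$.
\end{proof}

\section{Groups of units}\label{units}

\subsection{Realizable groups}
If $R$ is a nil algebra over a commutative unital ring $k$, then the unital ring $k \oplus R$ has the same characteristic as $k$, and
\[ (k \oplus R)^\times \cong k^\times \times (1+R). \]
This converts Theorem \ref{precise} into a statement about Fuchs' problem.

\begin{proof}[Proof of Theorem \ref{unitthm}]
Let $k$ be a finite field and let $R$ be given by Theorem \ref{precise}. Then $k \oplus R$ is an infinite local ring with residue field $k$ and finitely generated unit group. This proves (\ref{u-local}).

Suppose that $n = 2^a p_1 \cdots p_j$ has the form in (\ref{u-char}). Apply Theorem \ref{precise} with $k = \Z/2^a\Z$. Each element of $R$ generates a finite nilpotent ring whose order is a power of $2$, so $1+R$ is a $2$-group. The ring $(k \oplus R) \times \F_{p_1} \times \cdots \times \F_{p_j}$ has characteristic $n$, and its unit group is an infinite finitely generated $2$-group.

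For the converse we use two facts from \cite[\S 3]{cl}. If a ring of positive characteristic has a $2$-group of units, then its characteristic is a power of $2$ times a product of distinct Fermat primes. Also, a finite field of odd characteristic has a $2$-group of units only if it is a prime field or $\F_9$. By the first fact, it remains to exclude odd $n$. By the Chinese remainder theorem, it suffices to consider a ring $S$ of odd prime characteristic $p$ for which $G = S^\times$ is a finitely generated $2$-group, and to show that $G$ is finite.

If $x \in S$ were nonzero with $x^2 = 0$, then $1+x$ would have order $p$. So $S$ is reduced, and its idempotents are central. For $u \in G$, the ring $\F_p[u]$ is finite and reduced, and hence is a product of fields, each of which is $\F_p$ or $\F_9$. Every fourth power in $\F_9$ lies in $\F_3$. So in all cases $u^4$ is an $\F_p$-linear combination of idempotents, and is central. Thus $G/Z(G)$ is a finitely generated group of exponent dividing $4$, and such a group is finite by Sanov's theorem \cite{sanov}. Then $Z(G)$ is a finitely generated abelian torsion group, so $G$ is finite.
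\end{proof}

\subsection{Subgroups and representations}
We end with some properties of the groups $1+R$ for $k = \F_p$ and $e = 1$. They are infinite, finitely generated, residually finite $p$-groups.

\begin{remark}
A subgroup $H$ of finite index in $1+R$ is finitely generated, so it is closed. The descending chain $H(1+R^n)$ must stabilize, and therefore $H$ contains $1+R^n$ for some $n$. Hence the profinite completion of $1+R$ is $1 + \widehat{R}$.
\end{remark}

\begin{proposition}
Let $p \geq 29$, and let $R$ be the $\F_p$-algebra constructed for Theorem \ref{main}. Then $1+R$ has Kazhdan's property {\rm (T)}.
\end{proposition}

\begin{proof}
Ershov and Jaikin-Zapirain \cite{ej-t} proved the following in their study of Kac--Moody--Steinberg groups. If a group is generated by $d \geq 2$ elements of order dividing $p$, any two of which generate a nilpotent subgroup of class at most $2$, and if $p > (d-1)^2$, then the group has property (T).

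Our group is generated by the at most six elements $1+x$ with $x \in X$. Since $\omega$ is conjugacy-free, for any $x, y \in X$ we have $xy = 0$ or $yx = 0$. In particular $x^2 = 0$, so $(1+x)^p = 1$. It also follows that every monomial of degree $3$ in $x$ and $y$ vanishes. So $\langle 1+x, 1+y \rangle$ has class at most $2$, and the criterion applies because $p > 25$.
\end{proof}

\begin{ex}[All finite $p$-groups as subgroups]
Carry out the construction over $\F_p$ with the word of Proposition \ref{folding} and with $|X_a| = 2$ for every letter $a$. We claim that the finitely generated group $1+R$ contains a copy of every finite $p$-group.

Given $m \geq 1$, choose an odd integer $\ell \geq m$, and let $q$ be the least power of $2$ greater than $\ell+1$. Since $R_{m\ell} \neq 0$, there are monomials $u_1, \dots, u_m$ of degree $\ell$ with $u_1 \cdots u_m \neq 0$ in $R$. By Proposition \ref{folding} (\ref{position}), the pattern of $u_i$ determines its position in $\omega$ modulo $q$. If $u_i u_j$ is legal, then $(j-i-1)\ell \equiv 0 \pmod q$, which forces $j = i+1$. So $E_{i,i+1} \mapsto u_i$ defines a homomorphism to $R$ from the algebra of strictly upper triangular matrices of size $m+1$. Every nonzero ideal of that algebra contains $E_{1,m+1}$, whose image is nonzero, so the homomorphism is injective. Thus $1+R$ contains every unitriangular group over $\F_p$, and the claim follows.
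\end{ex}

\begin{question}
We do not know whether six is best possible in Theorem \ref{main}. What is the least number of generators of the adjoint group of a non-nilpotent radical ring? Can such a group be finitely presented?
\end{question}

\begin{thebibliography}{99}

\bibitem{ak} B. Amberg and L. Kazarin, \emph{On the adjoint group of a finite nilpotent $p$-algebra}, J. Math. Sci. (New York) \textbf{102} (2000).

\bibitem{bo} G. Badkobeh and P. Ochem, \emph{Avoiding conjugacy classes on the $5$-letter alphabet}, RAIRO Theor. Inform. Appl. \textbf{54} (2020).

\bibitem{bm} J. P. Bell and B. W. Madill, \emph{Iterative algebras}, Algebr. Represent. Theory \textbf{18} (2015).

\bibitem{cl} S. K. Chebolu and K. Lockridge, \emph{Fuchs' problem for $p$-groups}, J. Pure Appl. Algebra \textbf{223} (2019).

\bibitem{ej-t} M. Ershov and A. Jaikin-Zapirain, \emph{Property {\rm (T)} for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010).

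\bibitem{ej-pwd} M. Ershov and A. Jaikin-Zapirain, \emph{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. \textbf{677} (2013).

\bibitem{gors} G. Gamard, P. Ochem, G. Richomme and P. S\'e\'ebold, \emph{Avoidability of circular formulas}, Theoret. Comput. Sci. \textbf{726} (2018).

\bibitem{golod} E. S. Golod, \emph{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964).

\bibitem{gs} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964).

\bibitem{greenfeld} B. Greenfeld, \emph{Generating adjoint groups}, Proc. Edinb. Math. Soc. (2) \textbf{62} (2019).

\bibitem{sanov} I. N. Sanov, \emph{Solution of Burnside's problem for exponent $4$}, Leningrad State Univ. Annals Math. Ser. \textbf{10} (1940).

\bibitem{sysak} Ya. P. Sysak, \emph{The adjoint group of radical rings and related questions}, in: Ischia Group Theory 2010, World Scientific.

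\bibitem{watters} J. F. Watters, \emph{On the adjoint group of a radical ring}, J. London Math. Soc. \textbf{43} (1968).

\end{thebibliography}

\end{document}
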